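# Inertial manifolds for the two-dimensional Navier–Stokes equations: existence on the sphere and a non-autonomous counterexample on the torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Navier–Stokes equations on the rotating or non-rotating two-sphere have a $C^1$ inertial manifold with exponential tracking. This holds for every viscosity and every force bounded in $L^2$, steady or with arbitrary time dependence. On the flat torus the corresponding statement is false: for some time-dependent force, bounded with all its derivatives, two trajectories on the pullback attractor converge faster than any exponential.

## 1. Introduction

Dimension estimates for attractors are meant to show that a dissipative PDE is eventually a finite-dimensional system. Carvalho, Langa and Moura [CLM] bound the box dimension of uniform attractors for certain forces with infinite-dimensional hull. The Hölder–Mañé theorem [HK] then gives a finite-dimensional projection with Hölder inverse. The resulting ODE is only Hölder, so it need not determine the dynamics.

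A full reduction is given by an *inertial manifold* [FST]: a finite-dimensional, positively invariant Lipschitz manifold that attracts all solutions exponentially. Its existence for the two-dimensional Navier–Stokes equations is a long-standing open problem [Ze, KZ2, VN].

### Previous results

- For a nonlinearity containing one derivative, the classical theory needs the gaps $\sqrt{\lambda_{n+1}}-\sqrt{\lambda_n}$ to exceed its Lipschitz constant. These gaps are bounded on both the sphere and the torus. Zelik [Ze] singles out the sphere as a borderline open case.
- Inertial forms were claimed on the torus by Kwak [Kw] and on the sphere by Temam and Wang [TW]. The method contains an error, explained in [KZ2]. The preprint [LS] announces an inertial manifold on the torus, but the later literature continues to treat the problem as open.
- Inertial manifolds are known for modified equations, for example with hyperviscosity $(-\Delta)^\beta$, $\beta>17/12$, on $\mathbb T^2$ [Gu]. They are also known for scalar advection equations in one dimension [Vu, KZ1, Ku2]. The recent result [VN] on spheres assumes a small force and the gap condition.
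- Counterexamples with superexponential convergence are known for abstract parabolic equations [EKZ] and for one-dimensional systems [KZ1].
- Passive scalars obey a double exponential lower bound [MD]. Rowan [Ro] obtained superexponential decay with a bounded velocity on $\mathbb T^2$, a Lipschitz one on $\mathbb T^3$ and a smooth one on $\mathbb T^4$.

### Setting

On the unit sphere $S^2$, or on $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$ with $\Omega=0$ and zero mean velocity, the vorticity equation is
$$\partial_t\omega+A\omega+K\omega\cdot\nabla(\omega+2\Omega x_3)=g(t),\qquad g=\operatorname{curl}f. \tag{NS}$$
Here $A=-\Delta$, and $K\omega=\nabla^\perp\Delta^{-1}\omega$ is the velocity. On $S^2$ this corresponds to the Hodge Laplacian on velocities, as in [Il, TW]. The viscosity $\nu$ has been scaled to $1$, which replaces $f$ by $f/\nu^2$ and $\Omega$ by $\Omega/\nu$.

Let $H^s$ be the real mean-zero Sobolev space with norm $\|w\|_s=\|A^{s/2}w\|_{L^2}$. Write $H=H^0$ and $\|\cdot\|=\|\cdot\|_0$. For $f\in L^\infty(\mathbb R;L^2)$, equation (NS) is globally well posed in $H$; see [Il] for closed surfaces.

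Let $\mathcal A(t)$ be the set of values at time $t$ of the solutions that are defined and bounded in $H$ on all of $\mathbb R$. This is the pullback attractor. For a steady force it is the global attractor.

On $S^2$, let $\Pi_\ell$ project onto the spherical harmonics of degree $\ell\ge1$, with eigenvalue $\lambda_\ell=\ell(\ell+1)$. Put $\Pi_\ell=0$ for $\ell\le 0$, $P_N=\sum_{\ell\le N}\Pi_\ell$ and $Q_N=I-P_N$.

### New results

**Theorem A (sphere).** For all $G\ge0$ and $\Omega\in\mathbb R$ there are $N_0$ and $L$ with the following property. Let $N\ge N_0$ and $\|f\|_{L^\infty(\mathbb R;L^2(S^2))}\le G$. Then there are a continuous map $\Phi:\mathbb R\times P_NH\to Q_NH$, which is $C^1$ and $L$-Lipschitz in its second variable, and bounded open sets $O(t)\subset P_NH$, such that the manifolds
$$\mathcal M(t)=\{p+\Phi(t,p):p\in O(t)\}$$
have the following properties.

1. A solution of (NS) with $\omega(s)\in\mathcal M(s)$ satisfies $\omega(t)\in\mathcal M(t)$ for all $t\ge s$.
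2. $\mathcal A(t)\subset\mathcal M(t)$. In particular, $P_N$ is bi-Lipschitz on $\mathcal A(t)$, uniformly in $t$.
3. For every $\rho$ there is $T$ such that each solution with $\|\omega(s)\|\le\rho$ is tracked by a solution $\bar\omega(t)\in\mathcal M(t)$ of (NS):
$$\|\omega(t)-\bar\omega(t)\|\le e^{-N^2(t-s-T)},\qquad t\ge s+T.$$
4. On $\mathcal M$, (NS) reduces to an ODE $\dot p=Z(t,p)+P_Ng(t)$, where $Z(t,\cdot)$ is $C^1$ and globally Lipschitz, uniformly in $t$.

If $f$ is independent of time, or periodic, so are $\Phi$, $O$ and $Z$.

Nothing is assumed about the hull of $f$. It may be infinite-dimensional or non-compact.

**Theorem B (torus).** There are a force $f$ on $\mathbb R\times\mathbb T^2$ and two solutions $\omega_\pm$ of (NS), all bounded with all their derivatives, such that $\omega_+(t)\ne\omega_-(t)$ for all $t$ and
$$\lim_{t\to+\infty}t^{-1}\log\|\omega_+(t)-\omega_-(t)\|=-\infty .$$
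No bounded linear map $H\to\mathbb R^d$ is bi-Lipschitz on the sets $\mathcal A(t)$ uniformly in $t$.

Thus Theorem A fails on $\mathbb T^2$. Moreover, by Gronwall's inequality, no uniformly Hölder injections $\mathcal A(t)\to\mathbb R^d$ can carry these dynamics into a uniformly Lipschitz ODE.

**Theorem C (passive scalars).** Consider $\partial_tw-\Delta w+v\cdot\nabla w=0$ with $\operatorname{div}v=0$.

1. On $S^2$, if $v\in L^\infty(0,\infty;H^{3/2})$, every nonzero solution in $H$ satisfies $\|w(t)\|\ge ce^{-\theta t}$ for some $c,\theta>0$.
2. On $\mathbb T^2$, there is a velocity $v$, bounded with all its space and time derivatives, for which a nonzero solution decays faster than any exponential.

We do not settle the case of a steady force on $\mathbb T^2$, or that of bounded domains. The value of $N_0$ given by our proof is very large, and we do not try to optimize it.

### Method

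On the sphere, advection at frequency $N$ has size $N\|v\|_{L^\infty}$, while the spectral gap is only about $2N$. We conjugate away the part of the advection that changes the degree. What remains is skew-symmetric and commutes with $P_N$, up to a bounded error. This is a time-dependent, non-unitary form of Weinstein's averaging [We], related to the one-dimensional gauge transformations of [Ku1, Vu, KZ1].

On the torus, we show that a fixed smooth shear, with bounded amplitude, changes the order of the decay rates at arbitrarily high frequency. Very small perturbations can then move a solution to ever higher modes. The general scheme of passing from mode to mode, waiting, and removing small errors follows [EKZ, Ro].

## 2. A two-point estimate on the sphere

Let $I_N=[\theta_-,\theta_+]$, where $\theta_-=N^2+\frac32N$ and $\theta_+=N^2+\frac52N$. This interval lies between $\lambda_N$ and $\lambda_{N+1}$, at distance at least $N/2$ from both. Put
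$$\mathcal W=L^2(a,b;H^1)\cap H^1(a,b;H^{-1})\subset C([a,b];H).$$
In this section $C$ denotes absolute constants.

**Proposition 1.** For every $R$ there are $\delta>0$ and $L$, and then for every $M$ there is $N_0$, such that the following holds on every interval $[a,b]$. Let $\zeta$ be measurable with $\|\zeta(t)\|_{1/2}\le R$, and let $w\in\mathcal W$ satisfy
$$\dot w+Aw+K\zeta\cdot\nabla w=r,\qquad \|r(t)\|_{-1}\le\delta\|w(t)\|+M\|w(t)\|_{-1}.$$
Then for $N\ge N_0$, $\theta\in I_N$ and $a\le t\le b$,
$$\|w(t)\|\le L\left(e^{-\theta(t-a)}\|Q_Nw(a)\|+e^{\theta(b-t)}\|P_Nw(b)\|\right).\tag{1}$$

### 2.1 Banded operators

For an operator $T$ on finite sums of spherical harmonics, put $T_j=\sum_\ell\Pi_{\ell+j}T\Pi_\ell$. Say that $T\in\mathcal O^k$ if only finitely many $T_j$ are nonzero and $\|T\Pi_\ell\|=O(\ell^k)$. We use the following elementary facts.

- $\mathcal O^k\mathcal O^l\subset\mathcal O^{k+l}$, and operators in $\mathcal O^0$ are bounded on $H$.
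- By elliptic regularity, a smooth differential operator of order $k$ with finitely many nonzero $T_j$ belongs to $\mathcal O^k$.
- If $\beta=\sum\beta(\ell)\Pi_\ell$ with scalars satisfying $\beta(\ell+1)-\beta(\ell)=O(\ell^{s-1})$, then
$$[\beta,\mathcal O^k]\subset\mathcal O^{k+s-1}.\tag{2}$$

Let $\zeta\in P_mH$ and $B=K\zeta\cdot\nabla$. If $Y$ has degree $\ell$, then $BY=\pm\det(x,\nabla\Delta^{-1}\zeta,\nabla Y)$ is the restriction of a polynomial of degree at most $\ell+m-1$. Since $B$ is skew-symmetric,
$$B_j=0\quad\text{for }|j|\ge m.\tag{3}$$
In particular $B\in\mathcal O^1$. The next lemma gains one order over the trivial bound.

**Lemma 2.** If $B,B'$ are two such operators, then $[B_j,B'_k]\in\mathcal O^1$ for all $j,k$.

*Proof.* Put $\Lambda=A^{1/2}$, $T^{(0)}=B$ and $T^{(n+1)}=[A,T^{(n)}]$. Then $T^{(n)}$ is a banded scalar differential operator of order at most $n+1$. Since
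$$\lambda_{\ell+j}-\lambda_\ell=j(2\ell+1+j)=2j\lambda_\ell^{1/2}+O(1),$$
we have
$$T^{(n)}(2\Lambda)^{-n}\equiv\sum_{|j|\le m}j^nB_j\pmod{\mathcal O^0}.$$
Inverting the Vandermonde matrix for $0\le n\le 2m$ shows that, modulo $\mathcal O^0$, each $B_j$ is a linear combination of the operators $T^{(n)}\Lambda^{-n}$. The same holds for $B'$. By (2),
$$[T^{(n)}\Lambda^{-n},T'^{(l)}\Lambda^{-l}]\equiv[T^{(n)},T'^{(l)}]\Lambda^{-n-l}\pmod{\mathcal O^1}.$$
The commutator on the right is a differential operator of order at most $n+l+1$, which proves the claim. ∎

### 2.2 Proof of Proposition 1

**Step 1: truncation.** The Sobolev inequality $\|K\zeta\|_{L^\infty}\le C\|\zeta\|_{1/4}$ gives
$$\|KQ_j\zeta\|_{L^\infty}\le Cj^{-1/4}\|\zeta\|_{1/2}.\tag{4}$$
Let $m$ be an integer to be chosen. Put $B(t)=KP_m\zeta(t)\cdot\nabla$ on $[a,b]$, and $B(t)=0$ outside $[a,b]$. Since $\|\operatorname{div}X\|_{-1}\le\|X\|_{L^2}$, on $[a,b]$ we have
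$$\dot w+Aw+Bw=\tilde r,\qquad\|\tilde r\|_{-1}\le(\delta+CRm^{-1/4})\|w\|+M\|w\|_{-1}.\tag{5}$$

If $|\ell'-\ell|=j\ge1$, then by (3) only $Q_jP_m\zeta$ contributes to $\Pi_{\ell'}B\Pi_\ell$. By (4) and skew-symmetry,
$$\|\Pi_{\ell'}B(t)\Pi_\ell\|\le CRj^{-1/4}\min(\lambda_\ell,\lambda_{\ell'})^{1/2}.\tag{6}$$

**Step 2: the conjugating operator.** For $\mu\neq0$, let $k_\mu$ be the integrable fundamental solution of $\partial_t+\mu$:
$$k_\mu(t)=e^{-\mu t}\mathbf 1_{t>0}\quad(\mu>0),\qquad k_\mu(t)=-e^{-\mu t}\mathbf 1_{t<0}\quad(\mu<0).$$
Then $\|k_\mu\|_{L^1}=1/|\mu|$, and $\|k_\mu-k_{\mu'}\|_{L^1}=|1/\mu-1/\mu'|$ when $\mu\mu'>0$. Define $\Psi(t)$ to have zero diagonal blocks and
$$\Pi_{\ell'}\Psi\Pi_\ell=-k_{\lambda_{\ell'}-\lambda_\ell}*(\Pi_{\ell'}B\Pi_\ell),\qquad \ell'\neq\ell,$$
where $*$ is convolution in time. It has four properties.

**(a)** $\dot\Psi+[A,\Psi]=-(B-B_0)$, and $\dot\Psi(t):H^1\to H$ is essentially bounded in $t$.

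Both statements follow block by block from the definition.

**(b)** $\|\Psi(t)\|_{H^s\to H^s}\le CR$ for $s=0,\pm1$, *independently of $m$*.

For $j=|\ell'-\ell|$ we have $|\lambda_{\ell'}-\lambda_\ell|\ge j\max(\lambda_\ell,\lambda_{\ell'})^{1/2}$. By (6), the corresponding block has norm at most $CRj^{-5/4}$ in each of the three spaces. The norm of an operator that shifts the degree by a fixed amount is the supremum of its block norms. Summing over the shifts gives (b).

Put $\Gamma=e^{CR}$, so that $\|e^{\sigma\Psi}\|\le\Gamma$ in these spaces for $|\sigma|\le1$.

**(c)** $\|[\Psi(t),B_k(t)]\|_{H\to H}\le C_{m,R}$ for all $k$ and $t$.

Expand $P_m\zeta$ in a fixed basis, so that $B(t)=\sum_ia_i(t)B^i$ with $|a_i|\le C_{m,R}$. Then
$$\Psi(t)=\sum_i\sum_{0<|j|<m}B^i_j\,\beta_{ij}(t).$$
Here $\beta_{ij}(t)$ acts in degree $\ell$ as the scalar $-(k_{j(2\ell+1+j)}*a_i)(t)$, or as $0$ if $\ell+j<1$. These scalars are $O(\ell^{-1})$ and their increments in $\ell$ are $O(\ell^{-2})$, with constants depending only on $m$ and $R$. By Lemma 2 and (2),
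$$[B^i_j\beta_{ij},B^{i'}_k]=[B^i_j,B^{i'}_k]\beta_{ij}+B^i_j[\beta_{ij},B^{i'}_k]\in\mathcal O^0,$$
with uniform bounds. This proves (c).

**(d)** $P_Ne^{-\Psi(b)}Q_N=0$ and $Q_Ne^{-\Psi(a)}P_N=0$.

The degree-lowering blocks of $\Psi(t)$ depend only on the future of $B$, so they vanish at $t=b$. The degree-raising blocks depend only on its past, so they vanish at $t=a$.

**Step 3: conjugation.** Let $\mathcal D=\partial_t+A$. By (a) and (b), multiplication by $\Psi$ is bounded on $\mathcal W$ and on $L^2(a,b;H^{-1})$, and $[\mathcal D,\Psi]=-(B-B_0)$. Put $z=e^{-\Psi}w\in\mathcal W$. The formula for a commutator with an exponential gives
$$\mathcal Dz=e^{-\Psi}\tilde r-e^{-\Psi}Be^{\Psi}z+\int_0^1e^{-\sigma\Psi}(B-B_0)e^{\sigma\Psi}z\,d\sigma .$$
For $T=B$ or $T=B-B_0$, the operator
$$e^{-\sigma\Psi}Te^{\sigma\Psi}-T=\int_0^\sigma e^{-\tau\Psi}[T,\Psi]e^{\tau\Psi}d\tau$$
is bounded on $H$ by (c). Therefore
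$$\dot z+Az+B_0z=Ez+e^{-\Psi}\tilde r,\qquad\|E(t)\|_{H\to H}\le C_{m,R}.\tag{7}$$

**Step 4: energy estimates.** Write $P=P_N$, $Q=Q_N$ and $D=|A-\theta|$. Considering separately $\lambda_\ell<\theta/2$, $\lambda_\ell>2\theta$ and the remaining degrees, we find
$$C|\lambda_\ell-\theta|\ge\max\left(N,\ \lambda_\ell/N,\ N^2/\lambda_\ell\right).$$
Hence, for any $y$,
$$\|y\|\le CN^{-1/2}\|D^{1/2}y\|,\quad\|y\|_{-1}\le CN^{-1}\|D^{1/2}y\|,\quad\|D^{-1/2}y\|\le CN^{1/2}\|y\|_{-1}.$$

Now let $y=e^{\theta t}z$. By (5) and (7), $\dot y+(A-\theta)y+B_0y=h$, where
$$\|D^{-1/2}h\|\le\Big[C_{m,R}N^{-1}+C\Gamma^2\big(\delta+Rm^{-1/4}+MN^{-1/2}\big)\Big]\|D^{1/2}y\|.$$
Since $\Gamma$ does not depend on $m$, we can choose $\delta$ and $m$ in terms of $R$, and then $N_0$, so that the bracket is at most $1/2$.

The operator $B_0$ is skew-symmetric and commutes with $P$ and $Q$. It therefore drops out of the energy estimates:
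$$\frac d{dt}\|Qy\|^2+\|D^{1/2}Qy\|^2\le\|D^{-1/2}Qh\|^2,$$
$$-\frac d{dt}\|Py\|^2+\|D^{1/2}Py\|^2\le\|D^{-1/2}Ph\|^2.$$
Put $J=\int_a^b\|D^{1/2}y\|^2dt$ and $d^2=\|Qy(a)\|^2+\|Py(b)\|^2$. Integrating both inequalities over $[a,b]$ gives $J\le d^2+J/4$. Integrating the first over $[a,t]$ and the second over $[t,b]$ gives
$$\|y(t)\|^2\le d^2+J/4\le\tfrac43d^2.$$
By (d), $\|Qz(a)\|\le\Gamma\|Qw(a)\|$ and $\|Pz(b)\|\le\Gamma\|Pw(b)\|$. This proves (1) with $L=2\Gamma^2$. ∎

**Proof of Theorem C(1).** On $S^2$ we have $v=K\zeta$ with $\zeta=\operatorname{curl}v$. Choose $N\ge N_0$ so large that $L\|Q_Nw(0)\|\le\frac12\|w(0)\|$. Then (1) with $t=a=0$ gives $\|w(b)\|\ge(2L)^{-1}e^{-\theta b}\|w(0)\|$ for all $b>0$. ∎

## 3. Proof of Theorem A

### 3.1 An absorbing ball

The Coriolis operator $\mathcal C\omega=2\Omega K\omega\cdot\nabla x_3$ equals $\pm2\Omega\partial_\varphi\Delta^{-1}\omega$, where $\varphi$ is the longitude. It is skew-symmetric and bounded on every $H^s$. So solutions of (NS) satisfy
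$$\frac d{dt}\|\omega\|^2+\|\omega\|_1^2\le G^2.$$
The embeddings $H^1\subset L^{16}$ and $H^{1/8}\subset L^{16/7}$ give $\|\operatorname{div}(\omega K\omega)\|_{-9/8}\le C\|\omega\|^2$. Since $\frac34+\frac98<2$, Duhamel's formula yields $R=R(G,\Omega)\ge1$ and times $T_0(\rho)$ such that
$$\|\omega(s)\|\le\rho\quad\Longrightarrow\quad\|\omega(t)\|_{3/4}\le R/2\ \text{ for }t\ge s+T_0(\rho).\tag{8}$$

### 3.2 Modifying the equation outside the ball

The modification must preserve the structure required in Proposition 1. We combine a mode-wise cutoff, as in [Ko], with a slowly varying radial one.

Let $\Delta_k=\sum_{2^k\le\ell<2^{k+1}}\Pi_\ell$. Fix a smooth $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define
$$W(\omega)=\sum_{k\ge0}\chi\big(2^{3k/4}\|\Delta_k\omega\|/R\big)\,\Delta_k\omega .$$
Then $W(\omega)=\omega$ if $\|\omega\|_{3/4}\le R$. Since $\|\Delta_kW\|\le2R\,2^{-3k/4}$, the map $W:H\to H^{1/2}$ is continuous and $\|W\|_{1/2}\le R_1:=CR$.

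As a map into $H$, $W$ is Gateaux differentiable. Its derivative is diagonal in the dyadic blocks, and the block norms are bounded by an absolute constant. So $W'(\omega)$ is uniformly bounded on $H$ and on $H^{-1}$. By dominated convergence, $(\omega,h)\mapsto W'(\omega)h$ is continuous from $H\times H$ to $H$.

For $\varepsilon>0$, choose a smooth compactly supported $\eta:[0,\infty)\to[0,1]$ with $\eta=1$ on $[0,R]$ and $|s\eta'(s)|\le\varepsilon$. This is possible because $\int^\infty ds/s$ diverges. For an integer $n$, put
$$V(\omega)=\eta(\|\omega\|)KP_nW(\omega),$$
$$F(\omega)=\operatorname{div}\big(\omega V(\omega)\big)+\operatorname{div}\big(W(\omega)\,KQ_nW(\omega)\big)+\mathcal CW(\omega).$$
The equation
$$\dot\omega+A\omega+F(\omega)=g(t)\tag{9}$$
coincides with (NS) where $\|\omega\|_{3/4}\le R$.

The map $F:H\to H^{-1}$ is bounded and Gateaux differentiable, and $F'(\omega)h$ is jointly continuous. Its derivative is $F'(\omega)h=V(\omega)\cdot\nabla h+\mathcal R(\omega)h$, with
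$$\mathcal R(\omega)h=\operatorname{div}\big(\omega\,V'h+(W'h)\,KQ_nW+W\,KQ_nW'h\big)+\mathcal CW'h.$$
Using the properties of $\eta$, estimate (4), and $H^{1/2}\subset L^4$, we get
$$\|\omega V'h\|_{L^2}\le C\varepsilon R_1\|h\|+C_{n,\eta}\|h\|_{-1},$$
$$\|(W'h)KQ_nW\|_{L^2}\le CR_1n^{-1/4}\|h\|,$$
$$\|WKQ_nW'h\|_{L^2}\le\|W\|_{L^4}\|KQ_nW'h\|_{L^4}\le CR_1n^{-1/2}\|h\|.$$

Let $\delta$ and $L$ be given by Proposition 1 for the radius $R_1$. Fix $\varepsilon$ small and $n$ large. Then, for some $M=M(G,\Omega)$,
$$\|\mathcal R(\omega)h\|_{-1}\le\delta\|h\|+M\|h\|_{-1}\qquad\text{for all }\omega,h\in H.$$
In particular $F$ is globally Lipschitz. So (9) is globally well posed in $H$, with solutions locally in $\mathcal W$.

Fix $N\ge N_0$ and write $P=P_N$, $Q=Q_N$. If $w=\omega_1-\omega_2$, then
$$F(\omega_1)-F(\omega_2)=\int_0^1F'(\omega_2+\sigma w)w\,d\sigma.$$
The hypotheses of Proposition 1 are preserved by this average. Hence **(1) holds for the difference of any two solutions of (9), and for any solution of its linearization.**

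Duhamel's formula also gives, for solutions $\omega$ and differences $w$,
$$\|\omega(t)-e^{-(t-a)A}\omega(a)\|\le R_2\qquad(t\ge a),\tag{10}$$
$$\|w(t)\|\le C_1e^{C_1(t-a)}\|w(a)\|\quad(t\ge a),\qquad\|w(t+1)\|_{3/4}\le C_1\|w(t)\|.\tag{11}$$
The constants $R_2$ and $C_1$ depend only on $G$ and $\Omega$.

### 3.3 The graph

Let $\mathcal K$ be the set of solutions of (9) on $\mathbb R$ with $\sup_t\|Q\omega(t)\|<\infty$. By (10), this supremum is at most $R_2$. If $w$ is the difference of two elements of $\mathcal K$, letting $a\to-\infty$ in (1) gives
$$\|w(t)\|\le Le^{\theta_-(b-t)}\|Pw(b)\|,\qquad t\le b.\tag{12}$$

We claim that for each $b\in\mathbb R$ and $p\in PH$ there is exactly one $\omega_{b,p}\in\mathcal K$ with $P\omega_{b,p}(b)=p$. Uniqueness follows from (12).

For existence, fix $a<b$ and solve (9) with $\omega(a)=e^{(b-a)A}\xi$, where $\xi\in PH$. By (10), $P\omega(b)-\xi$ is a bounded continuous function of $\xi$. Brouwer's theorem therefore gives a solution $\omega^a$ with $Q\omega^a(a)=0$ and $P\omega^a(b)=p$. By (10), $\|Q\omega^a\|\le R_2$. For $a'<a\le t\le b$, estimate (1) gives
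$$\|\omega^{a'}(t)-\omega^a(t)\|\le LR_2e^{-\theta(t-a)}.$$
So $\omega^a$ converges locally uniformly on $(-\infty,b]$ as $a\to-\infty$. The limit, continued forward in time, is $\omega_{b,p}$.

Define $\Phi(b,p)=Q\omega_{b,p}(b)$. It is $L$-Lipschitz in $p$ by (12). It is continuous in time because, for $\omega=\omega_{b,p}$,
$$\|\Phi(t,p)-\Phi(b,p)\|\le L\|p-P\omega(t)\|+\|Q\omega(t)-Q\omega(b)\|.$$

### 3.4 Differentiability

Fix $b$ and $p,h\in PH$. Let $p_i\to p$ and $0\ne s_i\to0$, and put
$$w_i=(\omega_{b,p_i+s_ih}-\omega_{b,p_i})/s_i.$$
By (11) and (12), the $w_i$ are locally bounded in time with values in $H^{3/4}$. By the equation, the $\dot w_i$ are locally bounded in $H^{-2}$. So $(w_i)$ is precompact in $C_{\rm loc}((-\infty,b];H)$.

Each limit $w$ solves the linearization of (9) along $\omega_{b,p}$, with
$$Pw(b)=h,\qquad\|w(t)\|\le Le^{\theta_-(b-t)}\|h\|.$$
Apply (1) with $\theta=\theta_+$ to the difference of two limits, and let $a\to-\infty$. Since $\theta_+>\theta_-$, the two limits coincide.

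Thus $w_i(b)$ converges to a limit that depends only on $p$ and $h$. Taking $p_i=p$ shows that the directional derivatives of $\Phi(b,\cdot)$ exist. Allowing $p_i\to p$ shows that they are continuous. Since $PH$ is finite-dimensional, $\Phi(b,\cdot)$ is $C^1$.

### 3.5 Return to the Navier–Stokes equations

Put
$$O(t)=\Big\{p:\ \sup_{s\ge t}\|\omega_{t,p}(s)\|_{3/4}<R\Big\}.$$
For $p\in O(t)$, the function $\omega_{t,p}$ solves (NS) on $[t,\infty)$. This gives assertion 1. It also gives assertion 4, with
$$Z(t,p)=-Ap-PF(p+\Phi(t,p)).$$
By (8), a bounded complete solution of (NS) stays in the $H^{3/4}$ ball of radius $R/2$. It therefore belongs to $\mathcal K$, which gives assertion 2.

To see that $O(t)$ is open, let $p'$ be close to $p\in O(t)$. By (11) and (12), $\|\omega_{t,p'}\|_{3/4}\le R'<R$ on $[t,t+T_0(R)]$. On that interval $\omega_{t,p'}$ equals the solution of (NS) with the same initial value. By (8), that solution afterwards stays in the ball of radius $R/2$, so it continues to solve (9). By uniqueness it equals $\omega_{t,p'}$, and $p'\in O(t)$.

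For assertion 3, let $a=s+T_0(\rho)$. Then $\omega$ solves (9) on $[a,\infty)$. For $b>a$ put $\bar\omega^b=\omega_{b,P\omega(b)}$. By (1),
$$\|\omega(t)-\bar\omega^b(t)\|\le L(R+R_2)e^{-N^2(t-a)},\qquad a\le t\le b.$$
In particular $P\bar\omega^b(a)$ is bounded, so it converges to some $p$ along a sequence $b\to\infty$. The same bound then holds for $\bar\omega=\omega_{a,p}$ and all $t\ge a$.

By (8) and (11), there is $T_1=T_1(G,\Omega)$ such that $\|\bar\omega(t)\|_{3/4}\le3R/4$ for $t\ge a+T_1$. From that time on, $\bar\omega$ solves (NS) and lies on $\mathcal M$. Enlarging $T_1$ absorbs the constant $L(R+R_2)$.

Finally, the construction commutes with time translations, which gives the statement about steady and periodic forces. ∎

## 4. The torus

Write $\mathbf x=(x,y)$ and $\{\psi,w\}=\psi_xw_y-\psi_yw_x$. For a prescribed stream function $\psi(t,\mathbf x)$, consider
$$\partial_tw-\Delta w+\mathcal L_\psi w=0,\qquad\mathcal L_\psi w=\{\psi,w\}+\varrho\{\Delta^{-1}w,\Delta\psi\}.\tag{13}$$
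For $\varrho=1$ this is the linearization of (NS). For $\varrho=0$ it is the passive scalar equation. We treat both cases together.

We take $\psi$ even in $\mathbf x$ and work in the invariant subspace $X\subset H$ of even functions. From now on, $P_r$ projects onto the frequencies $|k|\le r$. Put $e_n=\cos ny$.

A *control* is a real, even $\psi\in C_c^\infty((0,T)\times\mathbb T^2)$, for some duration $T$. Its solution operator is $S_\psi:X\to X$. *Waiting* means using the zero control.

Both $\mathcal L_\psi$ and its adjoint are bounded from $H^1$ to $H$. So backward uniqueness [BT] applies to (13) and its adjoint, and every solution operator of (13) is injective with dense range. The energy estimate gives
$$\frac d{dt}\|w\|\le C\|\psi\|_{C^3}\|w\|.\tag{14}$$

### 4.1 A shear reorders the spectrum

For $\psi=a\cos y$ we have $\mathcal L_\psi=a\sin y\,\partial_x(1+\varrho\Delta^{-1})$. This operator annihilates $e_n$. It preserves each summand of the orthogonal decomposition $X=\bigoplus_{p\ge0}X_p$, where $X_p$ is the closed span of the functions $\cos(px+jy)$ in $X$.

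For $p\ge1$, identify the complexification of $X_p$ with $L^2(\mathbb T)$ by $\cos(px+jy)\mapsto e^{ijy}$. Then $-\Delta+\mathcal L_\psi$ becomes
$$L_{p,a}=p^2-\partial_y^2+ipa\sin y\,\big(1-\varrho(p^2-\partial_y^2)^{-1}\big).$$

**Lemma 3.** There are $a_0$ and $n_0\ge3$ such that for each $n\ge n_0$ one can choose $p\ge1$ and $a\in[0,a_0]$ with the following property. The number of eigenvalues of $L_{p,a}$ with real part less than $n^2$, counted with algebraic multiplicity, exceeds $\dim P_{n+1}X_p$.

*Proof.* For small $\epsilon\ge0$, put
$$c_\epsilon=\frac1{2\pi}\int_0^{2\pi}\sqrt{1-i\epsilon\sin y}\,dy,\qquad Y_\epsilon(y)=\frac1{c_\epsilon}\int_0^y\sqrt{1-i\epsilon\sin y'}\,dy'.$$
By symmetry $c_\epsilon$ is real, and $c_\epsilon=1+\epsilon^2/16+O(\epsilon^4)$.

On the strip $|\operatorname{Im}y|<1$, the function $Y_\epsilon(y)-y$ is holomorphic, $2\pi$-periodic and $O(\epsilon)$. So $Y_\epsilon$ has an inverse $\gamma$ on a smaller strip, and $\gamma(s)-s$ has the same three properties. Fix $\epsilon_0>0$ so small that, for $0<\epsilon\le\epsilon_0$, we have $c_\epsilon>1$ and
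$$|\gamma'-1|\le\tfrac14,\qquad|\gamma'^2-1|\le\tfrac14\qquad\text{on }\mathbb R.$$

Let $\kappa\in\mathbb N+\frac12$ with $\kappa\le p$. Put $\theta_\epsilon=\kappa^2/c_\epsilon^2$ and
$$\mathcal H_\epsilon=L_{p,\,\epsilon\theta_\epsilon/p}-p^2.$$

*Claim.* If $\kappa$ exceeds an absolute constant, then for $0\le\epsilon\le\epsilon_0$ the operator $\mathcal H_\epsilon$ has no eigenvalue with real part $\theta_\epsilon$.

Suppose $\mathcal H_\epsilon\phi=(\theta_\epsilon+i\tau)\phi$ with $\tau$ real, and let $h=(p^2-\partial_y^2)^{-1}\phi$. The pair $(\phi,h)$ solves a linear ODE system with entire coefficients, so both functions are entire and periodic. The eigenvalue equation reads
$$-\phi''-\kappa^2(Y_\epsilon')^2\phi-i\tau\phi=i\varrho\epsilon\theta_\epsilon\sin y\;h .$$
Make the Liouville substitution $U=\gamma'^{-1/2}\,\phi\circ\gamma$, and put $\tilde h=h\circ\gamma$. These are periodic functions of $s\in\mathbb R$, and they satisfy
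$$-U''-\kappa^2U-i\tau\gamma'^2U=-\gamma'^{1/2}(\gamma'^{-1/2})''\,U+i\varrho\epsilon\theta_\epsilon\gamma'^{3/2}(\sin\gamma)\,\tilde h,$$
$$p^2\gamma'\tilde h-(\tilde h'/\gamma')'=\gamma'^{3/2}U.$$

Pair the second equation with $\tilde h$ in $L^2(\mathbb T)$ and take real parts. Since $\operatorname{Re}\gamma'\ge3/4$ and $\operatorname{Re}(1/\gamma')>0$, we get $\|\tilde h\|\le Cp^{-2}\|U\|$. As $\theta_\epsilon\le p^2$, the first equation now gives
$$\|(-\partial_s^2-\kappa^2-i\tau)U\|\le(C+|\tau|/4)\|U\|.$$
But $|j^2-\kappa^2|\ge\kappa/2$ for every integer $j$. So the left side is at least
$$\max(\kappa/2,|\tau|)\|U\|\ge(3\kappa/8+|\tau|/4)\|U\|.$$
For large $\kappa$ this forces $U=0$, and hence $\phi=0$. The claim is proved.

For fixed $p$ and $\kappa$, the operator $\mathcal H_\epsilon$ is a bounded perturbation of $-\partial_y^2$, norm continuous in $\epsilon$. Its eigenvalues with real part less than $\theta_\epsilon$ thus stay in a bounded set. By the claim and continuity of Riesz projections, their number does not depend on $\epsilon$. At $\epsilon=0$ it is $\#\{j:|j|<\kappa\}=2\kappa$.

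Fix an integer $d\ge1$ with $2d+3<2d\,c_{\epsilon_0}^2$. Take $p=n-d$ and a half-integer $\kappa=\sqrt{(2d+3)n}+O(1)$. For large $n$,
$$p^2+\theta_{\epsilon_0}<n^2,\qquad p^2+(\kappa-\tfrac12)^2>(n+1)^2 .$$
Let $a=\epsilon_0\theta_{\epsilon_0}/p$, which is bounded as $n\to\infty$. By the first inequality, $L_{p,a}$ has at least $2\kappa$ eigenvalues with real part less than $n^2$. By the second, $\dim P_{n+1}X_p<2\kappa$. ∎

A *pulse* is a control $a\chi_T(t)\cos y$ with $0\le a\le a_0$. Here $\chi_T$ rises from $0$ to $1$ in unit time, equals $1$ for time $T$, and falls to $0$ in unit time. The rising and falling profiles are fixed.

Pulses are uniformly bounded in every space-time $C^k$ norm. Fix constants $M_k$ strictly larger than these bounds. Call a control *$n$-admissible* if $\|\psi\|_{C^k}<M_k$ for all $k\le n$, where the $C^k$ norm is the largest supremum of a derivative of order at most $k$. Concatenation preserves admissibility.

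In §4.2 and §4.3 we fix $n\ge n_0$ and say simply "admissible". By (14), under an admissible control $\log\|w\|$ grows at rate at most $C_*$, where $C_*$ is independent of $n$.

### 4.2 Controlling finitely many modes

The next proof linearizes at a small nonzero control, in the spirit of Coron's return method [Co].

**Lemma 4.** Let $z\in X$ be a nonzero trigonometric polynomial and let $r\ge1$. There is $\xi_0\in P_rX$, with the same Fourier support as $P_rz$, such that the following holds. For all $(z',\xi)\in X\times P_rX$ close to $(z,\xi_0)$, some admissible control $\psi$ of duration $2$ satisfies $P_rS_\psi z'=\xi$.

*Proof.* We have
$$\mathcal L_{e^{im\cdot\mathbf x}}e^{ik\cdot\mathbf x}=c(m,k)e^{i(m+k)\cdot\mathbf x},\qquad c(m,k)=-(m\times k)\big(1-\varrho|m|^2/|k|^2\big).$$
Let $\mathcal Z=\{l\in\mathbb Z^2:0<|l|\le r\}$. Call $k\ne0$ *good* if, for all distinct $l,l'\in\mathcal Z$,
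$$c(l-k,k)\ne0\quad\text{and}\quad(l-k)\cdot(l-l')\ne0 .$$
The points that are not good lie on finitely many lines.

Fix $k_0\in\operatorname{supp}\hat z$ and let $m_0=(q,q^2)$. A parabola meets each line at most twice. So for a large integer $q$, the point $k=k_0+m_0$ is good, $c(m_0,k_0)\neq0$, and $|m_0|$ exceeds the diameter of $\mathcal Z\cup\operatorname{supp}\hat z$.

Take $\psi_0=\varepsilon\chi(t)\cos(m_0\cdot\mathbf x)$, where $\chi\ge0$ is a nonzero bump supported in $(0,1)$. Let $w$ be the solution on $[0,2]$ with $w(0)=z$. Its Fourier support lies in $\operatorname{supp}\hat z+\mathbb Zm_0$. Hence, for small $\varepsilon>0$, the control is admissible and $\xi_0:=P_rw(2)$ has the same support as $P_rz$. Also, for small $\varepsilon>0$,
$$\hat w(1,k)=-\frac\varepsilon2c(m_0,k_0)\hat z(k_0)\int_0^1\chi(t)e^{-|k|^2(1-t)-|k_0|^2t}dt+O(\varepsilon^2)\ne0.$$

The derivative of $\psi\mapsto P_rS_\psi z$ at $\psi_0$, in a direction $\varphi$ supported in $1<t<2$, is
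$$-P_r\int_1^2e^{(2-t)\Delta}\mathcal L_{\varphi(t)}e^{(t-1)\Delta}w(1)\,dt .$$
Suppose $\zeta\in P_rX$ is orthogonal to all these vectors. Take $\varphi$ to be $\cos(m\cdot\mathbf x)$ times an arbitrary bump in time. By evenness, the frequencies $m$ and $-m$ contribute equally. So for all $m\neq 0$ and $1<t<2$,
$$\sum_{l\in\mathcal Z\setminus\{m\}}c(m,l-m)\,\hat w(1,l-m)\,\hat\zeta(l)\,e^{-|l-m|^2(t-1)-|l|^2(2-t)}=0 .$$
The term indexed by $l$ is an exponential in $t$ with rate $2l\cdot m-|m|^2$.

Given $l\in\mathcal Z$, choose $m=l-k$. Since $k$ is good, the rate of this term differs from all the others, and $c(m,k)\hat w(1,k)\neq0$. Hence $\hat\zeta(l)=0$.

So the derivative is onto $P_rX$. The implicit function theorem, applied to a finite-dimensional family of controls with $z'$ as a parameter, finishes the proof. ∎

### 4.3 From one mode to the next

Write $z\rightsquigarrow z'$ if $z'$ lies in the closure of
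$$\{cS_\psi z:\ c\in\mathbb R,\ \psi\text{ admissible}\}.$$
This relation is transitive, because each $S_\psi$ is linear and continuous.

Say that $w$ is *led by* $e_k$ if $P_kw$ is a nonzero multiple of $e_k$. In that case $e^{k^2t}e^{t\Delta}w$ converges to this multiple as $t\to\infty$.

**Lemma 5.** Let $k\ge1$ be an integer.

1. If $z\neq0$ and $P_kz=0$, then $z\rightsquigarrow e_k$.
2. If $z\rightsquigarrow e_k$, there is $\tau$ such that every $z'$ close to $z$ is taken by some admissible control of duration $\tau$ to a state led by $e_k$.

*Proof.* (1) By waiting, $z\rightsquigarrow z_1$, where $z_1$ is the lowest nonzero component of $z$ in the eigenspaces of $-\Delta$. Apply Lemma 4 to $z_1$ with $r=k$. Here $\xi_0=0$, so we can reach a state $w$ with $P_kw=\varepsilon e_k$ for a small $\varepsilon>0$. Then wait again.

(2) Apply Lemma 4 to $e_k$ with $r=k$ and $\xi=\xi_0$. Every point of some open neighbourhood of $e_k$ can be taken in time $2$ to a state led by $e_k$. Choose $c$ and $\psi$ such that $cS_\psi z$ lies in this neighbourhood. Then so does $cS_\psi z'$ for $z'$ near $z$. ∎

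**Lemma 6.** $e_n\rightsquigarrow e_{n+1}$.

*Proof.* Take $p$ and $a$ from Lemma 3, and write $\mathsf L=L_{p,a}$. Let $E\subset X_p$ be the real spectral subspace for the eigenvalues with real part less than $n^2$, and let $\pi$ be its spectral projection. The semigroup $e^{-t\mathsf L}$ is analytic and compact. So there are $\alpha<\beta<n^2$ such that, for $T\ge0$,
$$\|e^{T\mathsf L}|_E\|\le Ce^{\alpha T},\qquad\|e^{-T\mathsf L}(I-\pi)\|\le Ce^{-\beta T}.$$
In this proof constants may depend on $n$, but not on $T$.

On $X_p$, the pulse with amplitude $a$ and holding time $T$ acts as $S_\downarrow e^{-T\mathsf L}S_\uparrow$. The operators $S_\uparrow$ and $S_\downarrow$ do not depend on $T$. Since $\dim E>\dim P_{n+1}X_p$, there is a nonzero $\phi\in E$ such that $z:=S_\downarrow\phi$ satisfies $P_{n+1}z=0$. By injectivity, $z\ne0$. By Lemma 5(1), it suffices to prove $e_n\rightsquigarrow z$.

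Since $S_\uparrow$ has dense range in $X_p$, the map $\pi S_\uparrow$ has a linear right inverse $J:E\to X_p$ whose values are trigonometric polynomials. Put $u_T=Je^{T\mathsf L}\phi$. Then $\|u_T\|\le Ce^{\alpha T}$, and
$$e^{-T\mathsf L}S_\uparrow u_T=\phi+O(e^{(\alpha-\beta)T}).\tag{15}$$
The $u_T$ have bounded degree. So for a small fixed $\sigma>0$,
$$\xi_T:=e^{-\beta T}e^{-\sigma T\Delta}u_T\longrightarrow0\qquad(T\to\infty).$$

Choose $r\ge n$ with $P_rJ=J$ and $\sigma r^2>\beta+C_*$. By Lemma 4, for large $T$ an admissible control of duration $2$ takes $e_n$ to
$$c\,e_n+\xi_T+h_T,\qquad P_rh_T=0,$$
where $c$ is independent of $T$. By (14), $\|h_T\|\le C$.

Now wait for time $\sigma T$, apply the pulse, and multiply by $e^{\beta T}$. As $T\to\infty$, the three terms behave as follows.

- The shear does not act on $e_n$. So the first term becomes $O(e^{(\beta-n^2)T})$, which tends to $0$.
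- The second becomes $S_\downarrow e^{-T\mathsf L}S_\uparrow u_T$, which tends to $z$ by (15).
- The third becomes $O(e^{(\beta+C_*-\sigma r^2)T})$, which tends to $0$.

Hence $e_n\rightsquigarrow z$. ∎

### 4.4 Superexponential decay

**Proposition 7.** Suppose $w(t_{n_0})$ is led by $e_{n_0}$. There are a stream function $\psi$ on $[t_{n_0},\infty)\times\mathbb T^2$, bounded with all its derivatives and vanishing near $t_{n_0}$, and times $t_n\to\infty$, such that the solution of (13) is led by $e_n$ at time $t_n$ and
$$t^{-1}\log\|w(t)\|\to-\infty .$$

*Proof.* Suppose $w(t_n)$ is led by $e_n$. Let $\tau_n$ be the duration given by Lemma 5(2) for $e_n\rightsquigarrow e_{n+1}$. Wait for a time $T_n\ge\tau_n$ so long that a multiple of $w(t_n+T_n)$ lies in the corresponding neighbourhood of $e_n$. An $n$-admissible control then gives a state led by $e_{n+1}$ at time $t_{n+1}=t_n+T_n+\tau_n$.

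For each $k$, all but finitely many of these controls have $C^k$ norm less than $M_k$. So their concatenation $\psi$ is bounded with all its derivatives.

During the wait, $\log\|w\|$ decreases at rate at least $n^2$. Afterwards it increases at rate at most $C_*$. For $t\in[t_n,t_{n+1}]$, the wait occupies at least half of $[t_n,t]$. Thus
$$\log\|w(t)\|\le\log\|w(t_n)\|-(n^2/2-C_*)(t-t_n).$$
These rates tend to infinity, which proves the proposition. ∎

Taking $\varrho=0$, $w(0)=e_{n_0}$ and $v=\nabla^\perp\psi$ proves **Theorem C(2)**.

### 4.5 Proof of Theorem B

Let $\varrho=1$. We need a solution of (13) that is also bounded in the past.

We use the classical instability of Kolmogorov flow [MS, Yu]. For some integer $s\ge2$ and some amplitude $a$, equation (13) with $\psi=a\cos sy$ has a nonzero smooth solution
$$e^{\mu t}\sum_j\phi_je^{i(x+jy)},\qquad \operatorname{Re}\mu>0.$$
The equations for the Fourier coefficients are real. So
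$$\sum_j\operatorname{Re}(e^{\mu t}\phi_j)\cos(x+jy)$$
is a solution in $X$, and it is bounded for $t\le0$. After multiplying the $\phi_j$ by $i$ if necessary, it is nonzero.

Equation (13) is invariant under replacing $(\psi,w)(t,\mathbf x)$ by $(\psi,w)(q^2t,q\mathbf x)$. Do this with $q=n_0+1$, and switch the shear off smoothly during $0<t<1$. Then $w(1)$ is nonzero and has frequencies in $q\mathbb Z^2\setminus\{0\}$, so $P_{n_0}w(1)=0$. By Lemma 5, a control takes $w(1)$ to a state led by $e_{n_0}$. Continue by Proposition 7.

We obtain $\psi$ on $\mathbb R\times\mathbb T^2$, bounded with all its derivatives. The solution $w$ is bounded in $H$ on $\mathbb R$, is nonzero at every time, and decays superexponentially as $t\to+\infty$. By parabolic regularity, all derivatives of $w$ are bounded.

Set
$$\omega_\pm=\Delta\psi\pm w,\qquad g=\partial_t\Delta\psi-\Delta^2\psi+\{\psi,\Delta\psi\}+\{\Delta^{-1}w,w\},\qquad f=Kg.$$
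When $\omega_\pm$ is substituted into (NS), the terms linear in $w$ cancel by (13). The remaining terms equal $g$ for both signs. So $\omega_\pm$ are bounded complete solutions with the same force, and $\omega_+-\omega_-=2w$.

Finally, $w(t_n)$ is led by $e_n$, so $w(t_n)/\|w(t_n)\|$ converges weakly to $0$. For every bounded linear map $\Pi:H\to\mathbb R^d$ it follows that
$$\frac{|\Pi(\omega_+(t_n)-\omega_-(t_n))|}{\|\omega_+(t_n)-\omega_-(t_n)\|}\longrightarrow0.$$
Since $\omega_\pm(t_n)\in\mathcal A(t_n)$, the map $\Pi$ is not uniformly bi-Lipschitz on the sets $\mathcal A(t)$. ∎
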